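\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Wl}{\mathcal{W}}
\newcommand{\Ac}{\mathcal{S}}
\newcommand{\Ar}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\brak}[1]{\langle#1\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Flux}{Flux}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title[Polyakov's Formula for 3D Compact Electrodynamics]
{Polyakov's Formula for Wilson Loops of 3D Compact Electrodynamics}
\author{Claude}
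\date{Autonomous unpublished manuscript}
\keywords{lattice gauge theory, string tension, Coulomb gas, sine-Gordon transformation}

\begin{document}

\begin{abstract}
We consider $U(1)$ lattice gauge theory with Villain action in dimension three.
We prove that at weak coupling minus the logarithm of a Wilson loop is the least action of a
classical sine-Gordon field, up to a relative error which is exponentially small in the inverse
coupling, uniformly over all loops longer than the Debye length.
In particular the string tension is asymptotic to the value predicted by Polyakov, and large
polygonal loops decay according to the least Euclidean area they span.
This sharpens to an asymptotic equality the lower bound of G\"opfert and Mack \cite{GM}.
The main argument is a bound on partition functions of the monopole gas, obtained by splitting
the Coulomb potential into a short range part and a Gaussian part.
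\end{abstract}

\maketitle

\section{Introduction}

That magnetic monopoles confine electric charges in three-dimensional compact electrodynamics
was discovered by Polyakov \cite{Pol}, who also computed the confining force by solving a classical
sine-Gordon equation. We prove here that his computation is asymptotically exact.

The model assigns an angle $\mathsf a_l\in\R/2\pi\Z$ to each link $l$ of a cubic lattice.
If $\mathsf a_p$ is the oriented sum of the angles around a plaquette $p$, the \emph{Villain measure}
at inverse coupling $\beta>0$ is proportional to
\begin{equation}\label{villain}
 \prod_p\sum_{j\in\Z}\exp\Big(-\frac\beta2(\mathsf a_p+2\pi j)^2\Big)\prod_l d\mathsf a_l .
\end{equation}
The \emph{Wilson loop} $\Wl(\gamma)$ is the expected cosine of the sum of the angles along a closed
path $\gamma$. The \emph{string tension} is the limit $\sigma$ of $-(RT)^{-1}\log\Wl(\gamma_{R,T})$
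along large $R\times T$ rectangles.
Let $v$ be the Green function of $-\Delta$ on $\Z^3$, so that $v_0=v(0)=0.252731\ldots$ (see \cite{Wat}), and set
\begin{equation}\label{parameters}
 b=4\pi^2\beta,\qquad z=e^{-bv_0/2},\qquad m=\sqrt{2bz}.
\end{equation}
Monopoles form a Coulomb gas at inverse temperature $b$, \cite{BMK}, with activity $z$ and
\emph{Debye length} $1/m$. Polyakov's argument replaces this gas by a field $\theta$ with action
\begin{equation*}
 \frac1b\int\Big(\frac12|\nabla\theta|^2+m^2(1-\cos\theta)\Big)dx,
\end{equation*}
which is forced to wind by $2\pi$ around $\gamma$, and retains only the minimiser.
For a large flat loop the minimiser is a kink, whose action per unit area is $8m/b$.
The prediction is thus
\begin{equation}\label{polyakov}
 \sigma\sim\frac{8m}{b}=\frac{8}{\sqrt{2\pi^2\beta}}\,e^{-\pi^2v_0\beta},\qquad \beta\to\infty .
\end{equation}

Our main result, Theorem \ref{thm:main}, justifies the classical approximation for loops of arbitrary shape.
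If $S(\gamma)$ is the least value of the lattice version of the above action, then
\begin{equation*}
 -\log\Wl(\gamma)=\big(1+O(e^{-c\beta})\big)\,S(\gamma)
\end{equation*}
in infinite volume, uniformly over all loops of length at least $1/m$.
Formula \eqref{polyakov} follows (Theorem \ref{thm:tension}).
So does Wilson's area law in its geometric form: the area which governs a large polygon is that of the solution
to Plateau's problem in $\R^3$, rather than a number of plaquettes (Theorem \ref{thm:plateau}).

The closest earlier result is the theorem of G\"opfert and Mack \cite{GM}, who proved that
$\sigma\geq c\,m/b$ for large $\beta$ with some constant $c>0$. Upper bounds on $\sigma$ were studied by Ito \cite{Ito}.
To our knowledge \eqref{polyakov} has remained open since: the value $8$ appears in \cite{CPPV} as a
semiclassical estimate, and the recent account \cite{ABS} still records the rigorous result as an inequality.
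Recent mathematical work concerns confinement for the Wilson action, with a logarithmic potential
in \cite{Cha} and with an area law in \cite{Tom}; we do not treat that action.
Our method starts from the scheme by which Grotto and Romito \cite{GR} control partition functions of
point vortices. They split the Green function, represent its regular part by a Gaussian field, and estimate
the singular part directly. Splittings of this kind are also at the basis of the work on Debye screening
\cite{Bry,BF} and of \cite{GM}, where they are followed by a phase cell expansion. We replace that expansion by a
single estimate on partition functions, which loses nothing in the leading constant.

\subsection{General Outline and Notation}

Section \ref{sec:general} contains the statement and the proof of the main theorem.
The lower bound on $\Wl$ is a variational argument of a standard kind. The upper bound is the main point,
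and it is obtained as follows:
\begin{itemize}
 \item we split the Coulomb potential into a part of finite range and a regular part, the latter being
 the covariance of a Gaussian field with small variance;
 \item the finite range part is summed by a polymer expansion, and produces the cosine potential;
 \item we show that \emph{almost all} of the classical action in an arbitrary region can be removed from the
 Gibbs weight, in the presence of any Wilson loop, at a negligible cost per unit volume
 (Proposition \ref{prop:key});
 \item every field configuration has a region, taken from a small family, which carries almost all of $S(\gamma)$.
\end{itemize}
In Sections \ref{sec:rectangle} and \ref{sec:polygon} we evaluate $S(\gamma)$ for rectangles and for polygons.
Section \ref{sec:remarks} compares the result with mean field limits.

The letters $C,c$ denote positive absolute constants, which may change from line to line, while $C_b$ may depend on $b$.
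We always assume that $b$ is larger than a suitable absolute constant.
The symbols $\brak{\cdot,\cdot}$ and $\|\cdot\|$ refer to $\ell^2$ spaces.

\section{General Currents}\label{sec:general}

The gauge field lives on the lattice $\Z^3+(\frac12,\frac12,\frac12)$, whose cells we call links, plaquettes and cubes.
The cells of the dual lattice $\Z^3$ are called sites, edges and squares. Each cube is centred at a site,
each plaquette is crossed by an edge, and each link crosses a square.

A \emph{form} is a real function on oriented edges, odd under reversal. Norms of forms count each edge once.
For a function $\theta$ on sites we write $d\theta(x,y)=\theta_y-\theta_x$, and $d^*$ is the adjoint of $d$.
The circulation of a form around squares is denoted by $\curl$, and is regarded as a function on links.
A \emph{current} $\gamma$ is a finitely supported, integer valued, divergence free flow on links.
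Its length is $|\gamma|=\sum_l|\gamma_l|$, and $\kappa(\gamma)$ is the number of connected components of its support.
A finitely supported integer form $\nu$ \emph{spans} $\gamma$ if $\curl\nu=\gamma$; equivalently, $\nu$ is a surface of
plaquettes with boundary $\gamma$. Every current is spanned by some $\nu$, and two choices differ by $dh$
with $h$ integer valued and finitely supported.

\subsection{Wilson Loops and the Monopole Gas}

Let $D=\{-M,\dots,M\}^3$, and consider the measure \eqref{villain} on the links and plaquettes of the closed cubes
centred in $D$ (free boundary conditions). We denote by $\Wl_D(\gamma)$ the expectation of
$\cos\sum_l\gamma_l\mathsf a_l$, and by $\Wl(\gamma)$ its limit as $M\to\infty$.
The limit exists by Ginibre's inequality; in any case we prove our bounds for $\Wl_D(\gamma)$ and all large $M$.

Functions on $D$ are extended by zero. Let $L=d^*d$ be the Dirichlet Laplacian on $\R^D$, and $G=L^{-1}$.
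Given a form $\nu$ spanning $\gamma$ and supported on edges which meet $D$, put
\begin{equation*}
 \eta=-2\pi\,Gd^*\nu,\qquad \omega=d\eta+2\pi\nu .
\end{equation*}
Then $d^*\omega=0$ in $D$, so that for all $f\in\R^D$
\begin{equation}\label{hodge}
 d(f+\eta)+2\pi\nu=df+\omega,\qquad \|df+\omega\|^2=\brak{f,Lf}+\|\omega\|^2 .
\end{equation}
We recall the well-known monopole representation of \cite{BMK}.

\begin{lem}\label{lem:duality}
It holds
\begin{equation*}
 \Wl_D(\gamma)=e^{-\|\omega\|^2/2b}\,\frac{Z(\eta)}{Z(0)},\qquad
 Z(\eta)=\sum_{q\in\Z^D}e^{-\frac b2\brak{q,Gq}+i\brak{q,\eta}} .
\end{equation*}
\end{lem}

\begin{proof}
The plaquette weight in \eqref{villain} is proportional to $\sum_{k\in\Z}e^{-k^2/2\beta}e^{ik\mathsf a_p}$.
Integrating over the angles selects, up to an overall sign, the integer surfaces with boundary $\gamma$.
These are the forms $dh+\nu$ with $h\in\Z^D$. Hence
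\begin{equation*}
 \Wl_D(\gamma)=\sum_{\theta\in2\pi\Z^D}e^{-\|d\theta+2\pi\nu\|^2/2b}\Big/\sum_{\theta\in2\pi\Z^D}e^{-\|d\theta\|^2/2b}.
\end{equation*}
We conclude by \eqref{hodge} with $f=\theta-\eta$ and Poisson summation.
\end{proof}

\subsection{The Classical Action}

Let $\theta$ be a real function on $\Z^3$ and $\nu$ an integer form, both finitely supported.
With $F=d\theta+2\pi\nu$ and $A\subseteq\Z^3$ we set
\begin{equation*}
 s_x=\frac1{2b}\sum_{j=1}^3F(x,x+e_j)^2+2z(1-\cos\theta_x),\qquad \Ac_A(\theta,\nu)=\sum_{x\in A}s_x,
\end{equation*}
and we drop the subscript when $A=\Z^3$. Notice that $2z=m^2/b$.

\begin{defi}
The \emph{classical action} $S(\gamma)$ is the infimum of $\Ac(\theta,\nu)$ over all finitely supported $\theta$
and all $\nu$ spanning $\gamma$.
\end{defi}

Since $\curl F=2\pi\gamma$ and $\|\curl F\|^2\leq16\|F\|^2$, we always have
\begin{equation}\label{perimeter}
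 S(\gamma)\geq|\gamma|/b .
\end{equation}

\begin{thm}\label{thm:main}
There are absolute constants $b_0,C$ with the following property. Let $b\geq b_0$ and $\eps=e^{-b/7000}$.
Then for every current $\gamma$
\begin{equation}\label{main}
 (1-C\eps)S(\gamma)-C\eps\frac{\kappa(\gamma)}{bm}\leq-\log\Wl(\gamma)\leq(1+C\eps)S(\gamma).
\end{equation}
In particular, if each connected component of $\gamma$ has length at least $1/m$, then
\begin{equation*}
 -\log\Wl(\gamma)=(1+O(\eps))\,S(\gamma).
\end{equation*}
\end{thm}

The last statement follows from \eqref{main} and \eqref{perimeter}, since in that case $\kappa(\gamma)\leq m|\gamma|$.

\subsection{Potential Splitting and the Sine-Gordon Transformation}

We fix the parameters
\begin{equation*}
 \delta=\eps^7=e^{-b/1000},\qquad n=\lceil e^{b/400}\rceil,\qquad N=\lceil z^{-4/5}\rceil\geq n .
\end{equation*}
Since $0.1263<v_0/2<0.1264$, each of the quantities
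\begin{equation}\label{small}
 bn^{-1/2},\quad z^{-1}n^{12}e^{-b/6},\quad bn^4e^{-b/24},\quad zbN,\quad z^{-1}N^{-3/2},\quad m
\end{equation}
is $o(\delta)$ as $b\to\infty$. The \emph{bulk} is the set of sites of $D$ at distance more than $10N$ from the complement of $D$.

The operator $P=1-L/12$ satisfies $0\leq P\leq1$, and it is the transition matrix of a lazy random walk killed outside $D$.
We decompose
\begin{equation}\label{splitting}
 G=W_n+V_n,\qquad W_n=\frac1{12}\sum_{j=0}^{2n-1}P^j,\qquad V_n=\frac1{12}\sum_{j\geq2n}P^j=P^nGP^n .
\end{equation}
This is a discrete form of the heat kernel splitting mentioned in \cite{GR}.
The entries of $P^j$ are bounded by those of the lazy walk on $\Z^3$, hence by $Cj^{-3/2}$, and they coincide
with the latter at distance more than $j$ from the complement of $D$. Therefore
\begin{equation}\label{Wbounds}
 W_n\geq\tfrac1{12}\ \text{as an operator},\qquad W_n(x,y)=0\ \text{ if }|x-y|_1\geq2n,
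\end{equation}
and, for $x$ at distance more than $2n$ from the complement of $D$,
\begin{equation}\label{Vbounds}
 V_n(x,x)\leq Cn^{-1/2},\qquad |W_n(x,y)-v(x-y)|\leq Cn^{-1/2}.
\end{equation}

Let $\xi$ be a standard Gaussian vector in $\R^D$, with expectation $\EE$, and define
\begin{equation*}
 \Phi=\sqrt b\,G^{1/2}\xi,\qquad \phi=P^n\Phi,\qquad \psi=P^N\Phi .
\end{equation*}
The field $\phi$ has covariance $bV_n$ and enters the sine-Gordon transformation.
The much smoother field $\psi$ will play the role of the classical field.

\begin{lem}\label{lem:fields}
For every $\xi\in\R^D$,
\begin{equation}\label{pathwise}
 \brak{\psi,L\psi}\leq b\|\xi\|^2,\qquad \|\phi-\psi\|^2\leq\frac{bN}{12}\|\xi\|^2 .
\end{equation}
For $x$ in the bulk and $y$ adjacent to $x$,
\begin{equation}\label{variances}
 \EE(\phi_x-\psi_x)^2\leq\EE\phi_x^2\leq\delta,\qquad \EE(\psi_y-\psi_x)^2\leq\delta zb .
\end{equation}
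\end{lem}

\begin{proof}
We have $P^{2N}\leq1$, $(P^n-P^N)^2\leq1-P^N\leq NL/12$ and $(P^n-P^N)^2\leq P^{2n}$.
Together with \eqref{Vbounds} and \eqref{small}, these give all claims but the last.
Let $f$ be the indicator of $y$ minus that of $x$, so that $\EE(\psi_y-\psi_x)^2=b\brak{f,(G-W_N)f}$.
If we replace $D$ by $\Z^3$, then $\brak{f,Gf}$ increases by the Dirichlet principle, while $\brak{f,W_Nf}$ does not change.
With $\lambda(k)=\sum_j(2-2\cos k_j)\geq|\hat f(k)|^2$ we obtain
\begin{equation*}
 \brak{f,(G-W_N)f}\leq\int_{[-\pi,\pi]^3}\frac{|\hat f(k)|^2}{\lambda(k)}\Big(1-\frac{\lambda(k)}{12}\Big)^{2N}\frac{dk}{(2\pi)^3}
 \leq CN^{-3/2}\leq\delta z .\qedhere
\end{equation*}
\end{proof}

For $A\subseteq D$ and $f\in\R^D$, consider the partition function of the short range gas in the imaginary field $f$,
with charges excluded from $A$:
\begin{equation}\label{Xi}
 \Xi_A(f)=\sum_{q\in\Z^D,\ q|_A=0}e^{-\frac b2\brak{q,W_nq}}\,e^{i\brak{q,f}},\qquad \Xi=\Xi_\emptyset .
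\end{equation}
By \eqref{splitting}, the sine-Gordon transformation reads
\begin{equation}\label{sinegordon}
 Z(\eta)=\EE\,\Xi(\phi+\eta).
\end{equation}

\subsection{Controlling Partition Functions}

We begin with the short range part. We use the cluster expansion of Koteck\'y and Preiss \cite{KP}
in the following form, \cite[Theorem 1]{Uel}. Consider a countable set of polymers with a symmetric and reflexive
incompatibility relation $\nsim$, and functions $\bar w,\alpha\geq0$ such that $\sum_q\bar w(q)e^{\alpha(q)}<\infty$ and
\begin{equation}\label{kp}
 \sum_{q'\nsim q}\bar w(q')e^{\alpha(q')}\leq\alpha(q)\qquad\text{for all }q .
\end{equation}
If $|w|\leq\bar w$, the sum of $\prod w(q_i)$ over sets of pairwise compatible polymers equals
\begin{equation*}
 \exp\sum_{k\geq1}\sum_{q_1,\dots,q_k}\varphi(q_1,\dots,q_k)\prod_{i=1}^kw(q_i).
\end{equation*}
The coefficients $\varphi$ are real and symmetric, and equal $1$ for $k=1$. They depend only on the incompatibility graph of
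$(q_1,\dots,q_k)$ and vanish unless it is connected, in which case the sequence is called a \emph{cluster}. Moreover,
\begin{equation}\label{kpbound}
 \sum_{k\geq1}k\sum_{q_2,\dots,q_k}|\varphi(q_1,\dots,q_k)|\prod_{i=2}^k\bar w(q_i)\leq e^{\alpha(q_1)} .
\end{equation}

\begin{lem}\label{lem:polymer}
The functions $\Xi_A$ are even and strictly positive. Moreover:
\begin{enumerate}
 \item[(1)] if $A$ is contained in the bulk, then for all $f\in\R^D$
 \begin{equation*}
  \Big|\log\Xi(f)-\log\Xi_A(f)-2z\sum_{x\in A}\cos f_x\Big|\leq\delta z|A|;
 \end{equation*}
 \item[(2)] there is an absolutely convergent expansion $\log\Xi(f)=\sum_qg(q)\cos\brak{q,f}$, in which
 $\zeta_x=\sum_q|g(q)|\,|q_x|\,\|q\|_1$ satisfies $\zeta_x\leq(2+\delta)z$ in the bulk and
 $\zeta_x\leq\delta/(bn)$ everywhere.
\end{enumerate}
\end{lem}

\begin{proof}
Join two sites when their $\ell^1$ distance is less than $2n$. A polymer is a non-zero $q\in\Z^D$ with connected support,
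and two polymers are incompatible when the union of their supports is connected.
By \eqref{Wbounds}, $\Xi_A(f)$ is the partition function of the polymers which avoid $A$, with weights
\begin{equation*}
 w(q)=e^{-\frac b2\brak{q,W_nq}+i\brak{q,f}},\qquad |w(q)|\leq e^{-b\|q\|^2/24}.
\end{equation*}
Put $J=(4n)^3$, $t=1/(50J)$, $\bar w(q)=t^{\|q\|^2}$ and $\alpha(q)=|\supp q|$.
At most $(eJ)^{k-1}$ connected sets of $k$ sites contain a given site $x$, and $\sum_{j\neq0}t^{j^2}\leq3t$. Thus
\begin{equation*}
 \sum_{q:\,q_x\neq0}\bar w(q)e^{\alpha(q)}\leq\sum_{k\geq1}(eJ)^{k-1}(3et)^k\leq\frac1J,
\end{equation*}
which implies \eqref{kp}. Also $|w|\leq\bar w$ by \eqref{small}. Pairing each cluster with its opposite shows that
$\log\Xi_A$ is a real cosine series, whence $\Xi_A$ is positive and even.

Say that a cluster \emph{touches} $x$ if one of its polymers does not vanish at $x$, and define its size by $s=\sum_i\|q_i\|^2$.
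By \eqref{kpbound},
\begin{equation}\label{touch}
 \sum_{\text{clusters touching }x}|\varphi|\prod_i\bar w(q_i)\leq1,
 \qquad\text{while}\qquad \prod_i\frac{|w(q_i)|}{\bar w(q_i)}\leq\big(Cn^3e^{-b/24}\big)^s .
\end{equation}
Hence the sum of $s^2|\varphi|\prod|w(q_i)|$ over clusters touching $x$ is at most $Cn^3e^{-b/24}$,
and its part with $s\geq4$ is at most $Cn^{12}e^{-b/6}$.

Let now $x$ be in the bulk, and consider a cluster touching $x$ with $s=2$ or $s=3$. All of its charges are $\pm1$.
For $y\neq0$ we have $0\leq v(y)\leq v(e_1)=v_0-\frac16$, by the maximum principle. Therefore the energy $\brak{q,v*q}$ of a polymer
is $v_0$ if it has one charge, and at least $2v_0-2v(e_1)=\frac13$ if it has two. If it has three, at most two pairs have
opposite signs, and the energy is at least $3v_0-4v(e_1)=\frac23-v_0>\frac13$.
As $2v_0>\frac13$, in all cases the energies of the polymers in the cluster add up to at least $\frac13$.
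By \eqref{Vbounds}, $\prod|w(q_i)|\leq Ce^{-b/6}\leq Cn^9e^{-b/6}\prod\bar w(q_i)$.
Using \eqref{touch} once more, we conclude that
\begin{equation}\label{remainder}
 \sum_{\text{clusters touching }x,\ s\geq2}s^2|\varphi|\prod_i|w(q_i)|\leq Cn^{12}e^{-b/6}=o(\delta z).
\end{equation}
The two clusters of size $1$ at $x$ contribute $2z_x\cos f_x$, where $z_x=e^{-bW_n(x,x)/2}=z(1+o(\delta))$.

Since $\log\Xi-\log\Xi_A$ is the sum over clusters touching $A$, point (1) follows.
For point (2), group the clusters according to their total charge $q=\sum_i q_i$, note that
$|q_x|\,\|q\|_1\leq s^2$, and use \eqref{small}.
\end{proof}

We shall use twice the elementary inequality
\begin{equation}\label{cosine}
 1-\cos(a+a')\leq(1+\eps)(1-\cos a)+a'^2/\eps,
\end{equation}
which follows from $|\sin\frac{a+a'}2|\leq|\sin\frac a2|+\frac{|a'|}2$.
We now come to the central estimate. It rests on the positivity of the Fourier coefficients in \eqref{Xi},
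as do the correlation inequalities of Fr\"ohlich and Park \cite{FP}.

\begin{prop}\label{prop:key}
For every current $\gamma$, every form $\nu$ spanning it as above, and every subset $A$ of the bulk,
\begin{equation*}
 e^{-\|\omega\|^2/2b}\;\EE\Big[\Xi(\phi+\eta)\,e^{(1-\eps)\Ac_A(\psi+\eta,\nu)}\Big]\leq e^{C\eps^5z|A|}\,Z(0).
\end{equation*}
\end{prop}

\begin{proof}
Denote by $\|\cdot\|_A$ the norm restricted to the sites $x\in A$ or, for forms, to the edges $(x,x+e_j)$ with $x\in A$.
By \eqref{hodge} and \eqref{cosine},
\begin{equation*}
 (1-\eps)\Ac_A(\psi+\eta,\nu)-\frac{\|\omega\|^2}{2b}\leq Q(\xi)+2z\sum_{x\in A}\big(1-\cos(\phi_x+\eta_x)\big),
\end{equation*}
where
\begin{equation*}
 Q(\xi)=\frac{1-\eps}{2b}\|d\psi+\omega\|_A^2+\frac{2z}\eps\|\phi-\psi\|_A^2-\frac{\|\omega\|^2}{2b}.
\end{equation*}
By Lemma \ref{lem:polymer}(1), the cosine terms are cancelled if we remove the charges from $A$.
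The left-hand side in the statement is thus at most
\begin{equation}\label{step1}
 e^{(2+\delta)z|A|}\;\EE\big[\Xi_A(\phi+\eta)\,e^{Q(\xi)}\big].
\end{equation}

The expectation in \eqref{step1} is a sum of Gaussian integrals. Let $\frac12\brak{\xi,H\xi}$ be the quadratic part
of $Q$, obtained by setting $\omega=0$. By \eqref{pathwise} and \eqref{small},
$\frac{2z}\eps\|\phi-\psi\|^2\leq\frac\eps4\|\xi\|^2$. Together with \eqref{hodge} and \eqref{pathwise}, this shows that
\begin{equation*}
 0\leq H\leq1-\frac\eps2,\qquad Q(\xi)\leq\frac12\|\xi\|^2\quad\text{for all }\xi .
\end{equation*}
Completing the square, there are therefore $\xi_0\in\R^D$ and a constant $Q_0\geq0$ such that
\begin{equation*}
 Q(\xi)-\tfrac12\|\xi\|^2=-Q_0-\tfrac12\brak{\xi-\xi_0,(1-H)(\xi-\xi_0)} .
\end{equation*}
For every $u\in\R^D$ it follows that
\begin{equation*}
 \big|\EE\,e^{i\brak{u,\xi}+Q(\xi)}\big|
 =\frac{e^{-Q_0}e^{-\frac12\brak{u,(1-H)^{-1}u}}}{\det(1-H)^{1/2}}
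 \leq\frac{\EE\,e^{i\brak{u,\xi}}}{\det(1-H)^{1/2}} .
\end{equation*}
We apply this to each term of \eqref{Xi}, bounding the phases $e^{i\brak{q,\eta}}$ by $1$, and we get
\begin{equation}\label{step2}
 \EE\big[\Xi_A(\phi+\eta)\,e^{Q(\xi)}\big]\leq\det(1-H)^{-1/2}\,\EE\,\Xi_A(\phi).
\end{equation}
The current no longer appears on the right-hand side. By \eqref{variances},
\begin{equation}\label{step3}
 -\frac12\log\det(1-H)\leq\frac{\Tr H}\eps
 \leq\frac1\eps\,\EE\Big[\frac1b\|d\psi\|_A^2+\frac{4z}\eps\|\phi-\psi\|_A^2\Big]\leq\frac{C\delta}{\eps^2}\,z|A| .
\end{equation}

It remains to put the charges back. Let $\EE_A$ be the expectation under the probability measure with density
proportional to $\Xi_A(\phi)$. Since
\begin{equation*}
 \EE\big[e^{i\brak{q,\phi}}\cos\phi_x\big]=e^{-\frac b2\brak{q,V_nq}}\,e^{-\frac b2V_n(x,x)}\cosh\big(b(V_nq)_x\big),
\end{equation*}
we have $\EE_A\cos\phi_x\geq e^{-bV_n(x,x)/2}\geq1-\delta$ in the bulk.
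Lemma \ref{lem:polymer}(1) and Jensen's inequality then give
\begin{equation}\label{step4}
 \frac{Z(0)}{\EE\,\Xi_A(\phi)}=\EE_A\frac{\Xi(\phi)}{\Xi_A(\phi)}
 \geq\exp\Big(2z\sum_{x\in A}\EE_A\cos\phi_x-\delta z|A|\Big)\geq e^{(2-3\delta)z|A|}.
\end{equation}
Collecting \eqref{step1}--\eqref{step4} and recalling that $\delta=\eps^7$ concludes the proof.
\end{proof}

\subsection{Localising the Classical Action}

Proposition \ref{prop:key} has an error proportional to $|A|$, so we need to find the action $S(\gamma)$ in a region which is not
too large. This step is deterministic. Let
\begin{equation*}
 \ell=\lceil1/m\rceil,\qquad K=\lceil1/\eps\rceil,\qquad \mu=z\ell^3,
 \qquad\text{so that}\qquad e^{b/20}\leq\mu\leq\frac C{bm}.
\end{equation*}
We partition $\Z^3$ into blocks $B_i=\ell i+\{0,\dots,\ell-1\}^3$, $i\in\Z^3$, and we let $\hat B_i$ be the union of $B_i$ and its
$26$ neighbours. Distances between indices are taken in the supremum norm. For a set $I$ of indices,
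$A(I)$ is the union of the blocks whose index is within distance $K$ of $I$.

Given $\gamma\neq0$, let $I_0$ be the set of those $i$ for which a link of $\gamma$ crosses a square with a vertex in $\hat B_i$.
A connected set of $k$ links is close to at most $C(1+k/\ell)$ blocks, hence
\begin{equation}\label{base}
 |I_0|\leq C\big(\kappa(\gamma)+m|\gamma|\big).
\end{equation}

\begin{prop}\label{prop:local}
For every $\gamma\neq0$ there is a finite family $\mathcal I$ of finite sets $I\supseteq I_0$, with at most
$(CK^3)^k$ members of cardinality $k$, which has the following property.
For every finitely supported $\theta$ and every $\nu$ spanning $\gamma$, some $I\in\mathcal I$ satisfies
\begin{equation}\label{local}
 \Ac_{A(I)}(\theta,\nu)\geq(1-C\eps)S(\gamma),\qquad \Ac_{A(I)}(\theta,\nu)\geq c\mu\,(|I|-|I_0|).
\end{equation}
\end{prop}

\begin{proof}
Call $i$ \emph{bad} if $i\in I_0$ or $\Ac_{\hat B_i}>c_0\mu$, where $c_0$ is a small absolute constant, and \emph{good} otherwise.
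We first construct a real valued lift of $\theta$ on the good blocks.

If $i$ is good, $\nu$ has no curl in the box $\hat B_i$. There is then a function $\tilde\theta$ on $\hat B_i$ with
$\tilde\theta\equiv\theta$ modulo $2\pi$ and $d\tilde\theta=F$. We choose it so that its average $\bar\theta$ lies in $[-\pi,\pi]$.
By Poincar\'e's inequality and $b\ell^2\leq2/z$,
\begin{equation*}
 z\sum_{x\in\hat B_i}(\tilde\theta_x-\bar\theta)^2\leq C\Ac_{\hat B_i}.
\end{equation*}
Since $\bar\theta^2\leq2(\tilde\theta_x-\bar\theta)^2+\pi^2(1-\cos\theta_x)$ for each $x$, we deduce
\begin{equation}\label{lift}
 z\sum_{x\in\hat B_i}\tilde\theta_x^2\leq C_1\Ac_{\hat B_i}\leq C_1c_0z\ell^3
\end{equation}
with $C_1$ absolute. If two such boxes intersect, their intersection is a box with at least $\ell^3$ sites, on which the two lifts differ
by a constant in $2\pi\Z$. Choosing $c_0=1/C_1$, \eqref{lift} forces this constant to vanish.
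So we have a single function $\tilde\theta$ on the union of the boxes $\hat B_i$ with $i$ good.

Let $k_*=\lceil27S(\gamma)/(c_0\mu)\rceil$. We take for $\mathcal I$ the family of sets $I\supseteq I_0$ with
$|I|\leq|I_0|+k_*$, such that every point of $I$ is joined to $I_0$ by a chain in $I$ with steps of length at most $K$.
To count those with $|I|=k$, explore $I$ starting from $I_0$ and record, for each of its points,
which of the $J=(2K+1)^3$ nearby indices are newly found in $I$. This gives at most
$\binom{kJ}{k-|I_0|}\leq(eJ)^k$ possibilities.

Given $(\theta,\nu)$, start from $I_0$ and add, one at a time, bad indices within distance $K$ of the current set.
Stop when none is left, or when $k_*$ have been added. The resulting set $I$ belongs to $\mathcal I$.
Each site lies in $27$ boxes $\hat B_i$, so
\begin{equation*}
 \Ac_{A(I)}\geq\frac{c_0\mu}{27}(|I|-|I_0|).
\end{equation*}
This is the second bound in \eqref{local}. If $k_*$ indices have been added, it also implies the first.

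Otherwise, denoting by $\rho(i)$ the distance from $i$ to $I$, all indices with $1\leq\rho(i)\leq K$ are good.
We cut off the configuration in this region, choosing the place by De Giorgi's averaging argument.
For $r\in\{1,\dots,K-3\}$ let
\begin{equation*}
 \chi_x=\min\Big\{1,\Big(r+1-\ell^{-1}\operatorname{dist}_\infty\big(x,\textstyle\bigcup_{i\in I}B_i\big)\Big)_+\Big\}.
\end{equation*}
This function is $\ell^{-1}$-Lipschitz. It equals $1$ on blocks with $\rho\leq r$, and $0$ on blocks with $\rho\geq r+2$. Define
\begin{equation*}
 (\theta',F')=(\theta,F)\ \text{ on }\{\rho\leq r\},\qquad
 (\theta',F')=\big(\chi\tilde\theta,\,d(\chi\tilde\theta)\big)\ \text{ on }\{\rho\geq r\}.
\end{equation*}
On the overlap the two definitions of $F'$ agree, and those of $\theta'$ agree modulo $2\pi$; we keep either of the latter.
Each edge and each square lies entirely in one of the two regions, and $\gamma$ crosses no square of the second.
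Hence $\nu'=(F'-d\theta')/2\pi$ is an integer form spanning $\gamma$, and $\theta'$ is finitely supported.

The action density of $(\theta',\nu')$ is unchanged where $\rho\leq r-1$, and it vanishes where $\rho\geq r+3$.
At a site $x$ of the remaining blocks we have $|F'(x,y)|\leq|F(x,y)|+|\tilde\theta_x|/\ell$ and
$1-\cos\theta'_x\leq\tilde\theta_x^2/2$. As $(b\ell^2)^{-1}\leq2z$, \eqref{lift} yields
\begin{equation*}
 S(\gamma)\leq\Ac(\theta',\nu')\leq\Ac_{A(I)}(\theta,\nu)+C\sum_{i:\ r\leq\rho(i)\leq r+2}\Ac_{\hat B_i}(\theta,\nu).
\end{equation*}
All the boxes in the last sum are contained in $A(I)$. Averaging over $r$ we find
$S(\gamma)\leq(1+C/K)\Ac_{A(I)}(\theta,\nu)$, as required.
\end{proof}

\subsection{Proof of the Main Theorem}

We may assume that $\gamma\neq0$.

\begin{proof}[Proof of Theorem \ref{thm:main}, upper bound on $\Wl$.]
Fix $\nu$ spanning $\gamma$. The family $\mathcal I$ of Proposition \ref{prop:local} is finite and does not depend on $D$,
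so for large $D$ all the sets $A(I)$ lie in the bulk. For each value of $\xi$ we apply that proposition to $\theta=\psi+\eta$.
We write $1-\eps=(1-2\eps)+\eps$ and use the two bounds in \eqref{local} respectively, obtaining
\begin{equation*}
 1\leq\sum_{I\in\mathcal I}\exp\Big((1-\eps)\Ac_{A(I)}(\psi+\eta,\nu)-(1-C\eps)S(\gamma)-c\eps\mu(|I|-|I_0|)\Big).
\end{equation*}
Multiply by the positive quantity $e^{-\|\omega\|^2/2b}\,\Xi(\phi+\eta)/Z(0)$ and take expectations.
By Lemma \ref{lem:duality} and \eqref{sinegordon}, the left-hand side becomes $\Wl_D(\gamma)$.
On the right-hand side we use Proposition \ref{prop:key}, together with $z|A(I)|\leq C\eps^{-3}\mu|I|$.
Since $CK^3\leq e^{\eps^2\mu}$ for large $b$,
\begin{align*}
 \Wl_D(\gamma)&\leq e^{-(1-C\eps)S(\gamma)}\sum_{k\geq|I_0|}\exp\big(C\eps^2\mu k-c\eps\mu(k-|I_0|)\big)\\
 &\leq\exp\big(-(1-C\eps)S(\gamma)+C\eps^2\mu|I_0|\big).
\end{align*}
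Finally, $\mu|I_0|\leq C\kappa(\gamma)/(bm)+CS(\gamma)$ by \eqref{base} and \eqref{perimeter}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, lower bound on $\Wl$.]
Fix a finitely supported $\theta$ and a form $\nu$ spanning $\gamma$, and let $D$ be so large that both are supported in the bulk.
Put $f=\theta-\eta$ and $\theta'=\eta+P^nf=\theta-(1-P^n)f$. Translating $\Phi$ by $f$ in \eqref{sinegordon},
\begin{equation*}
 \frac{Z(\eta)}{Z(0)}=e^{-\brak{f,Lf}/2b}\;\EE_\emptyset\Big[e^{-\brak{\Phi,Lf}/b}\,\frac{\Xi(\phi+\theta')}{\Xi(\phi)}\Big],
\end{equation*}
where $\EE_\emptyset$ has density proportional to $\Xi(\phi)$, and is therefore invariant under $\Phi\mapsto-\Phi$.
By Jensen's inequality and Lemma \ref{lem:polymer}(2),
\begin{equation*}
 -\log\frac{Z(\eta)}{Z(0)}\leq\frac{\brak{f,Lf}}{2b}+\sum_qg(q)\,\EE_\emptyset[\cos\brak{q,\phi}]\,\big(1-\cos\brak{q,\theta'}\big).
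\end{equation*}
Subadditivity of $|\sin|$ and the Cauchy--Schwarz inequality give
$1-\cos\brak{q,\theta'}\leq\|q\|_1\sum_x|q_x|(1-\cos\theta'_x)$.
So the last sum is at most $\sum_x\zeta_x(1-\cos\theta'_x)$, which by \eqref{cosine} is bounded by
\begin{equation*}
 (1+\eps)(2+\delta)z\sum_x(1-\cos\theta_x)+\frac{\delta}{\eps bn}\|(1-P^n)f\|^2 .
\end{equation*}
As $(1-P^n)^2\leq nL/12$, the last term is at most $\eps\brak{f,Lf}/2b$.
By \eqref{hodge}, $\brak{f,Lf}+\|\omega\|^2=\|d\theta+2\pi\nu\|^2$. Lemma \ref{lem:duality} now shows that
$-\log\Wl_D(\gamma)\leq(1+C\eps)\Ac(\theta,\nu)$. We let $D$ increase to $\Z^3$ and then minimise over $(\theta,\nu)$.
\end{proof}

\section{The Case of a Rectangle}\label{sec:rectangle}

What is left is to evaluate $S(\gamma)$. The next two lemmas are lattice versions of the classical arguments of
Bogomolny \cite{Bog} and of Modica and Mortola \cite{MM}.

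\begin{lem}\label{lem:calibration}
Let $X$ be a form on $\Z^3$ such that $d^*X=0$ and $\sum_jX(x,x+e_j)^2\leq1$ for all $x$. If $\nu$ spans $\gamma$, then
\begin{equation*}
 S(\gamma)\geq\frac{8m}{b(1+m)}\brak{X,\nu}.
\end{equation*}
\end{lem}

\begin{proof}
Since $d^*X=0$, the right-hand side does not depend on the choice of $\nu$, so it is enough to bound $\Ac(\theta,\nu)$.
The function $\Psi(a)=\int_0^a2|\sin(u/2)|\,du$ satisfies $\Psi(a+2\pi)=\Psi(a)+8$. On the edge $(x,y)$, with $y=x+e_j$,
\begin{equation*}
 \Psi\big(\theta_x+F(x,y)\big)-\Psi(\theta_x)=d(\Psi\circ\theta)(x,y)+8\nu(x,y).
\end{equation*}
The left-hand side is bounded in absolute value by $2|\sin(\theta_x/2)||F(x,y)|+F(x,y)^2/2$, because $\Psi'$ is $1$-Lipschitz.
We multiply by $X(x,y)$ and sum. With $|F_x|^2=\sum_jF(x,x+e_j)^2$,
\begin{equation*}
 8\brak{X,\nu}\leq\sum_x\Big(\frac{|F_x|^2}{2m}+2m\sin^2\frac{\theta_x}2+\frac{|F_x|^2}2\Big)
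 \leq\frac{b(1+m)}m\,\Ac(\theta,\nu).\qedhere
\end{equation*}
\end{proof}

If $\Sigma$ is an oriented polyhedral surface in general position with respect to $\Z^3$, we let $\nu_\Sigma$ be the form
which counts, with signs, the crossings of each edge through $\Sigma$.

\begin{lem}\label{lem:kink}
Let $\Sigma$ be an oriented triangle or rectangle in $\R^3$, whose plane contains no site and whose boundary meets no edge.
There is a function $\theta_\Sigma$, bounded by $C$ and supported within distance $C_b$ of $\Sigma$, such that
\begin{equation*}
 \Ac(\theta_\Sigma,\nu_\Sigma)\leq\frac{8m}b(1+Cm)\,|\Sigma|+C_b(1+|\partial\Sigma|),
\end{equation*}
where $|\Sigma|$ is the area and $|\partial\Sigma|$ the perimeter.
\end{lem}

\begin{proof}
For a function $\vartheta$ on $\R$ put $\mathcal E=\frac12\vartheta'^2+1-\cos\vartheta$. The kink $\vartheta(a)=4\arctan e^a$
has $\int\mathcal E=8$. We modify it for $|a|\geq\log(1/m)$, so that it equals $0$ or $2\pi$ for $|a|\geq1+\log(1/m)$, while
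\begin{equation*}
 |\vartheta'|+|\vartheta''|\leq Ce^{-|a|},\qquad \int\mathcal E\leq8+Cm .
\end{equation*}
Let $u$ be the signed distance from the plane of $\Sigma$. We define
$\theta_\Sigma(x)=\vartheta(mu(x))-2\pi\mathbf 1_{u(x)>0}$ if $x$ projects orthogonally into $\Sigma$, and $\theta_\Sigma(x)=0$ otherwise.

The sites within distance $C_b$ of $\partial\Sigma$ contribute at most $C_b(1+|\partial\Sigma|)$.
At any other site $x$, either $s_x=0$, or the unit cube centred at $x$ projects into $\Sigma$ and
$F=d(\vartheta(mu))$ on the edges at $x$. In the second case Taylor's formula and $|\nabla u|=1$ give
\begin{equation*}
 s_x\leq\frac{m^2}b\int_{x+[-\frac12,\frac12]^3}\Big(\mathcal E(mu(y))+Cm\,e^{-m|u(y)|}\Big)dy .
\end{equation*}
The sum of these terms is at most $\frac mb(8+Cm)|\Sigma|$.
\end{proof}

\begin{thm}\label{thm:tension}
Let $b\geq b_0$, and let $\gamma_{R,T}$ be the boundary of an $R\times T$ rectangle of plaquettes.
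Every limit point $\sigma$ of $-(RT)^{-1}\log\Wl(\gamma_{R,T})$ as $R,T\to\infty$ satisfies
\begin{equation*}
 \sigma=\frac{8m}b\,(1+O(\eps))=\frac8{\sqrt{2\pi^2\beta}}\,e^{-\pi^2v_0\beta}\,\big(1+O(e^{-c\beta})\big).
\end{equation*}
\end{thm}

\begin{proof}
Apply Lemma \ref{lem:calibration} to the form which equals $1$ on all edges directed along the normal of the rectangle,
and $0$ on the perpendicular ones. Apply Lemma \ref{lem:kink} to the rectangle itself. We get
\begin{equation*}
 \frac{8m}{b(1+m)}\,RT\leq S(\gamma_{R,T})\leq\frac{8m}b(1+Cm)\,RT+C_b(R+T),
\end{equation*}
and we conclude by Theorem \ref{thm:main}, since $m\leq\eps$.
\end{proof}

\begin{rmk}
Theorem \ref{thm:main} also determines the potential between two static charges at every distance $R\geq1$.
Let $S_2(R)$ be the analogue of $S$ on $\Z^2$, where $\curl\nu$ equals $+1$ and $-1$ on two squares at distance $R$ along an axis.
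Restricting a configuration to the $T$ planes crossed by the sides of length $T$ gives $S(\gamma_{R,T})\geq TS_2(R)$.
Repeating a planar configuration in these planes gives $\limsup_TS(\gamma_{R,T})/T\leq S_2(R)$.
Hence all limit points of $-T^{-1}\log\Wl(\gamma_{R,T})$ as $T\to\infty$ equal $(1+O(\eps))S_2(R)$, uniformly in $R$.
\end{rmk}

\section{The Case of a Polygon}\label{sec:polygon}

Let $\Gamma$ be a closed oriented polygon in $\R^3$. It need not be planar or simple.
Its \emph{least area} $\Ar(\Gamma)$ is the infimum of the total area of finite families of oriented triangles whose boundaries
add up to $\Gamma$. For a divergence free vector field $Y$, let $\Flux(Y,\Gamma)$ be its flux through any such family.
We use the following form of Federer's duality theorem \cite{Fed}:
\begin{equation}\label{federer}
 \Ar(\Gamma)=\sup\big\{\Flux(Y,\Gamma):\ Y\text{ smooth and Lipschitz},\ \operatorname{div}Y=0,\ |Y|\leq1\big\}.
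\end{equation}
It combines the duality between real chains and closed forms with the equality of real and integer least mass in
codimension one; smoothness of $Y$ is obtained by convolution. For a simple planar polygon a constant field attains the supremum.

For $t>0$, let $\Gamma_t$ be a translate of $t\Gamma$, by a vector of length at most $1$, in general position with respect to $\Z^3$.
We define the current $\gamma_t$ on each link as the signed number of crossings of $\Gamma_t$ through the corresponding square.
If a polyhedral surface $\Sigma$ in general position has boundary $\Gamma_t$, then $\nu_\Sigma$ spans $\gamma_t$.

\begin{thm}\label{thm:plateau}
Let $b\geq b_0$. For every closed polygon $\Gamma$, all limit points of $-t^{-2}\log\Wl(\gamma_t)$ as $t\to\infty$ equal
\begin{equation*}
 \frac{8m}b\,\Ar(\Gamma)\,(1+O(\eps)),
\end{equation*}
with an implied constant which does not depend on $\Gamma$.
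\end{thm}

\begin{proof}
Here $O(t)$ may depend on everything but $t$. Since $\kappa(\gamma_t)\leq|\gamma_t|=O(t)$, by Theorem \ref{thm:main}
it suffices to prove the statement for $t^{-2}S(\gamma_t)$.

Let $Y$ be as in \eqref{federer}, and let $X$ be the form whose value on an edge is the flux of $Y(\cdot/t)$ through the
plaquette crossed by that edge. Then $d^*X=0$, and $\sum_jX(x,x+e_j)^2\leq(1+C_Y/t)^2$.
The curves $\gamma_t$ and $t\Gamma$ together bound a surface of area $O(t)$, so
$\brak{X,\nu}=t^2\Flux(Y,\Gamma)+O(t)$ whenever $\nu$ spans $\gamma_t$.
Lemma \ref{lem:calibration}, applied to $X/(1+C_Y/t)$, and \eqref{federer} give
\begin{equation*}
 \liminf_{t\to\infty}t^{-2}S(\gamma_t)\geq\frac{8m}{b(1+m)}\,\Ar(\Gamma).
\end{equation*}

Conversely, let $\Sigma_1,\dots,\Sigma_k$ be triangles whose boundaries add up to $\Gamma$. Dilate and translate them together with $\Gamma$.
Then move each of them by a vector, bounded uniformly in $t$, so that the planes of any two parallel triangles are
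at distance more than $2C_b+2$, with $C_b$ as in Lemma \ref{lem:kink}. We join each triangle to its previous position by three parallelograms.
We obtain a surface $\Sigma$ with boundary $\Gamma_t$, and we put it in general position by an arbitrarily small perturbation,
which does not affect $\gamma_t$.

Let $\theta$ be the sum of the functions which Lemma \ref{lem:kink} associates with the moved triangles.
Both $\theta$ and $\nu_\Sigma$ are bounded uniformly in $t$.
Only $O(t)$ sites are within distance $C_b+1$ of a parallelogram or of two different triangles, since triangles
which come that close are transversal. At all other sites the action density is that of a single triangle, or zero. Therefore
\begin{equation*}
 S(\gamma_t)\leq\Ac(\theta,\nu_\Sigma)\leq\frac{8m}b(1+Cm)\,t^2\sum_{i=1}^k|\Sigma_i|+O(t).
\end{equation*}
We let $t\to\infty$ and then minimise over the triangles.
\end{proof}

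\begin{rmk}
Taking for $\Gamma$ a square in an arbitrary plane, we see that the string tension is isotropic up to a factor $1+O(\eps)$.
Taking a square traversed $k$ times, for which the least area is multiplied by $k$ by \eqref{federer},
we see that the tension between charges $\pm k$ is $8k(m/b)(1+O(\eps))$, uniformly in $k\geq1$.
\end{rmk}

\section{Concluding Remarks: a Comparison with Mean Field Limits}\label{sec:remarks}

A cube whose side is the Debye length contains about $2z/m^3=1/(bm)$ monopoles, and two monopoles at that distance
interact with an energy of order $bm$. Within one such cube, the gas is thus in the central limit scaling of \cite{GR}:
the coupling is the inverse of the number of particles. This is why the splitting \eqref{splitting} is effective.
The question is however a different one. In \cite{GR} the domain is fixed, and bounds on partition functions yield Gaussian fluctuations.
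A Wilson loop forces instead a large deviation, of order $1/(bm)$ in each of arbitrarily many cubes,
and the volume is sent to infinity before the coupling is removed.

In this respect Theorem \ref{thm:tension} is analogous to the convergence of the surface tension of Kac models to its
van der Waals value, \cite{ABCP,BBBP}. The use of exponential moments in a Peierls argument goes back to
Glimm, Jaffe and Spencer \cite{GJS}. The particular feature of Proposition \ref{prop:key} is that the coefficient of the action can be
taken arbitrarily close to $1$ while the loop is present. The loop is then removed by positivity, in \eqref{step2},
and we never need to compare the partition functions on the two sides of a contour.

We have not optimised the rate $\eps$. Our estimates are too coarse to detect the transverse fluctuations of the
confining string, which affect $\log\Wl$ only below the order of the area. They also rely on the Gaussian form of the dual model,
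and we make no claim on the analogue of \eqref{polyakov} for the Wilson action.

\end{document}
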